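\documentclass[a4paper,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Lev}{\mathcal{L}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diag}{diag}

\title[A Wong--Rosay theorem at points of finite type]{A local Wong--Rosay theorem at boundary points of finite type, in every dimension}
\author{Claude}
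\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a domain of a complex manifold is biholomorphic to a weighted homogeneous polynomial model as soon as an orbit of its automorphism group accumulates at a smooth pseudoconvex boundary point of finite type. Nothing is assumed about the dimension, the rest of the boundary, the rank of the Levi form, or the way in which the orbit approaches the point. The dilation of the model is not given by the hypotheses. As in Pecastaing's work on conformal Lorentz geometry, it is found as a hyperbolic Jordan component in a Zariski closure.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

How much of a domain can be recovered from a single boundary point at which its automorphism group degenerates? At a strictly pseudoconvex point, everything can. By the theorem of Wong and Rosay (\cite{wong}, \cite{rosay}, and \cite{gkk} for domains in manifolds), a domain having an orbit that accumulates at such a point is biholomorphic to the ball. This is the complex counterpart of the Ferrand--Obata theorem in conformal geometry, and its hypothesis is purely local.

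When the Levi form degenerates, the ball has to be replaced by a family of polynomial domains, and one is led to the following question (see \cite{ik} for its history).

\medskip
\noindent\textit{If an orbit of $\Aut(\Omega)$ accumulates at a pseudoconvex boundary point of finite type, must $\Omega$ be biholomorphic to a weighted homogeneous polynomial model?}
\medskip

Here $\Omega$ is a connected open subset of a complex manifold of dimension $n+1\geq 2$. It need not be relatively compact, hyperbolic or pseudoconvex.

\begin{dfn}
We say that $p\in\partial\Omega$ is a \textit{point of finite type} if, near $p$, the domain $\Omega$ is a pseudoconvex side of a $C^\infty$ hypersurface, and if the D'Angelo type of this hypersurface at $p$ is finite. The last condition means that its normalized orders of contact with germs of holomorphic curves at $p$ are bounded.
\end{dfn}

\begin{dfn}
Let $m_1,\dots,m_n\geq2$ be integers. Let $P$ be a real plurisubharmonic polynomial on $\C^n$, without holomorphic or antiholomorphic monomials, such that $P(t^{1/m_1}z_1,\dots,t^{1/m_n}z_n)=tP(z)$ for $t>0$. The domain
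\[
\Omega_P=\{(z,w)\in\C^n\times\C \mid \Im w>P(z)\}
\]
is called a \textit{model} if the origin is a point of finite type.
\end{dfn}

In $\C^2$, following the work of Bedford and Pinchuk \cite{bp88}, the question was answered by Berteloot. Verma \cite{verma} later studied real-analytic points without pseudoconvexity.

\begin{thm*}[\cite{berteloot}]
A domain of $\C^2$ having an orbit that accumulates at a point of finite type is biholomorphic to a model.
\end{thm*}

In higher dimension, the local results in the literature restrict the shape of the boundary. Polynomial realizations of $\Omega$ were obtained at convex points by Gaussier \cite{gaussier97}, and at points of Levi corank one by Do and Ninh \cite{dn}. Ninh and Nguyen \cite{nn} treated $h$-extendible points, that is, points at which the boundary is osculated by a model \cite{yu}, provided that the orbit is non-tangential in a weighted sense. These proofs rescale $\Omega$ along the orbit, and the extra hypotheses provide the polydiscs by which one rescales.

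Other results restrict the dynamics. Kim and Yoccoz \cite{ky} classified the germs of hypersurfaces that admit a contraction. S.-Y. Kim \cite{kim} and A. Zimmer \cite{zimmer} obtained a model for \textit{smoothly bounded} domains of finite type having, respectively, a hyperbolic accumulation point or at least two accumulation points.

Our main result answers the question with no restriction of either kind.

\begin{thm}\label{thm:main}
Let $\Omega$ be a domain in a complex manifold of dimension $n+1\geq2$, and let $p\in\partial\Omega$ be a point of finite type. Assume that $f_j(o)\to p$ for some $o\in\Omega$ and some sequence $f_j\in\Aut(\Omega)$. Then there is a biholomorphism from $\Omega$ onto a model $\Omega_P$. It can be chosen so as to extend to a $C^\infty$ diffeomorphism from a neighbourhood of $p$ in $\overline\Omega$ onto a neighbourhood of $0$ in $\overline{\Omega_P}$, sending $p$ to $0$.
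\end{thm}

Every model satisfies the hypothesis at the origin, thanks to its dilations. The theorem is therefore a characterization of the pairs $(\Omega,p)$. It also shows that $h$-extendibility, which had to be assumed before, is automatic.

\begin{cor}
Under the hypotheses of Theorem \ref{thm:main}, the point $p$ is $h$-extendible, the germ $(\partial\Omega,p)$ is CR equivalent to a real algebraic germ, $\Omega$ is diffeomorphic to $\R^{2n+2}$, and $\Aut(\Omega)$ contains the group of increasing affine maps of $\R$. In particular, if $\Aut(\Omega)$ is discrete, none of its orbits accumulates at a point of finite type.
\end{cor}

The difficult situation is the one where the inverse sequence also tends to $p$. No contraction is then at hand, and a priori $\Aut(\Omega)$ could be discrete. In this situation the model is of a special kind, which appears in the work of Bedford and Pinchuk \cite{bp91}, \cite{bp94}.

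\begin{prop}\label{prop:parabolic}
In the setting of Theorem \ref{thm:main}, assume moreover that $f_j^{-1}(o)\to p$. Then the conclusion of Theorem \ref{thm:main} holds, and every monomial $z^\alpha\bar z^\beta$ of $P$ satisfies $\sum\alpha_k/m_k=\sum\beta_k/m_k=1/2$.
\end{prop}

\subsection*{Organization of the proof}

The strategy comes from Pecastaing's paper \cite{pecastaing} on essential conformal actions. There, the given group is used to select a point and an algebraic group of jets at this point. A hyperbolic Jordan component in this algebraic group yields a local flow foreign to the action, and the contraction rates of this flow determine the geometry. We follow the same plan. However, a weakly pseudoconvex hypersurface comes with no Cartan connection, and Gromov's integrability theorem, on which \cite{pecastaing} relies, is not available. Orders of contact with formal curves will take the place of curvature, and the hidden flow will be integrated by a scaling argument.

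Section \ref{s:tools} contains the analytic tools. Section \ref{s:contraction} treats the case where $f_j^{-1}(o)$ stays away from $p$, in which one of the $f_j$ is a contraction.

In Section \ref{s:main} we assume that $f_j^{-1}(o)\to p$. A Harnack inequality for the $f_j$ produces a holomorphic vector field $T$ whose flow is defined on the upper half-plane. Proposition \ref{prop:dilation} says that the Taylor series of $T$ at $p$ conceals a dilation for which the boundary is asymptotically homogeneous. We first use this proposition to finish the proof, and we establish it in Section \ref{s:dilation}.

\subsection*{Conventions and notations}

We abbreviate plurisubharmonic to psh, and write $\Lev u(X)=\sum u_{j\bar k}X_j\bar X_k$. The unit disc is $\D$. The symbols $\lesssim$ and $\asymp$ hide positive constants. Maps $h_k$ are \textit{eventually defined} on a manifold $M$ if each compact subset of $M$ lies in the domain of $h_k$ for large $k$. The flow of a holomorphic vector field $T$ solves $\dot Z=T(Z)$. Along its real flow, a real function $u$ has derivative $2\Re Tu$.

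We use freely the $L^1_{\rm loc}$ compactness of psh functions and Hartogs' lemma (\cite{hormander}, \S3.2). We also use the following consequence of the mean value inequality, applied along a chain of balls: a positive plurisuperharmonic function on a connected manifold which is $\geq1$ on a given nonempty open set is bounded below, on each compact set, by a positive constant independent of the function. Finally, a real algebraic linear group contains the elliptic, hyperbolic and unipotent Jordan components of its elements, together with the real powers of the hyperbolic ones (\cite{morris}, \S4.3).

\medskip
\noindent\textbf{Fixed global notations.} The objects $\Omega,p,o,f_j$ are those of Theorem \ref{thm:main}, and we pass to subsequences without changing the notation. The set $\Sigma$ of points of finite type is open in $\partial\Omega$ \cite{dangelo}. Near a point of $\Sigma$ we work in a holomorphic chart, with a smooth defining function $\rho$, and we put $\delta=-\rho$. Thus $\delta$ is comparable to the distance to the boundary.

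\section{Holomorphic maps near a point of finite type}\label{s:tools}

\subsection{A barrier comparable to the boundary distance}

\begin{thm*}[\cite{catlin}, Theorem 9.2]
Let $q\in\Sigma$. There are a neighbourhood $U_0$ of $q$ and $\kappa\in(0,1/4)$ such that, for all small $\epsilon>0$, some smooth function $\lambda_\epsilon$ satisfies $|\lambda_\epsilon|\leq1$ and $\Lev\lambda_\epsilon(X)\geq\epsilon^{-4\kappa}|X|^2$ on $U_0\cap\{0<\delta<\epsilon\}$.
\end{thm*}

It will be essential that the following function is comparable to $-\delta$, and not merely to a power of $\delta$.

\begin{lem}\label{lem:barrier}
Let $V$ be a neighbourhood of $q\in\Sigma$. There are $c>0$ and a continuous psh function $\varphi:\Omega\to[-c,0)$, equal to $-c$ outside a compact subset of $V$, which near $q$ is smooth in $\Omega$ and satisfies
\[
\varphi=-\delta+O(\delta^{1+\kappa}),\qquad \Lev\varphi(X)\geq\delta^{1-\kappa}|X|^2 .
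\]
\end{lem}

\begin{proof}
We evaluate all forms on a unit vector $X$, and put $\sigma=|\partial\rho(X)|$. For real functions $a$ and $\lambda$, completing a square gives
\begin{equation}\label{eq:square}
\Lev(a^2e^\lambda)\geq e^\lambda\bigl(a^2\Lev\lambda+\Lev(a^2)-4|\partial a(X)|^2\bigr).
\end{equation}
Choose $\chi\in C_c^\infty((1/8,1))$ equal to $1$ on $[1/4,1/2]$, and set
\[
\varphi_0=-\delta+A\delta^{1+\kappa}+\sum_{k\text{ large}}2^{-k(1+\kappa)}\chi(2^k\delta)^2\exp(\lambda_{2^{-k}}).
\]
At each point, at most three terms of the sum are nonzero, and $2^{-k}\asymp\delta$ for these. By \eqref{eq:square},
\[
\Lev\varphi_0\geq\Lev\rho-C_A\delta^\kappa|\Lev\rho|+(\kappa A-C)\delta^{\kappa-1}\sigma^2+c_0\delta^{1-3\kappa},
\]
with $C$ and $c_0>0$ independent of $A$. Fix $A$ such that $\kappa A-C\geq1$. Pseudoconvexity gives $\Lev\rho\geq-C'(\sigma+\delta)$, so the first two terms add up to at least $-2C'(\sigma+\delta)$ when $\delta$ is small. Since $2C'\sigma\leq\delta^{\kappa-1}\sigma^2+C'^2\delta^{1-\kappa}$, we get $\Lev\varphi_0\geq\delta^{1-\kappa}$ and $-\varphi_0\asymp\delta$ on $\Omega\cap V_0$, for a small ball $V_0\Subset V$ centred at $q$.

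It remains to globalize $\varphi_0$. Let $0\leq\beta\leq1$ be a smooth function equal to $0$ near $q$ and to $1$ near $\partial V_0$. The function $\lambda=-(-\varphi_0)^{\kappa/2}$ is bounded and satisfies $\Lev\lambda\gtrsim\delta^{-\kappa/2}$. Take an integer $m$ with $\kappa(m-1)\geq2$. By \eqref{eq:square},
\[
\Lev\bigl(\beta^{2m}(e^\lambda-2)\bigr)\geq c_1\beta^{2m}\delta^{-\kappa/2}-C\beta^{2m-2}\geq-C''\delta,
\]
because the middle term can be negative only where $\beta^2\lesssim\delta^{\kappa/2}$. Hence $\varphi_1=\varphi_0+\beta^{2m}(e^\lambda-2)$ is psh where $\delta$ is small. As $\varphi_1\leq\varphi_0-\beta^{2m}$, for small $c$ the function $\max(\varphi_1,-c)$, extended by $-c$, has the required properties.
\end{proof}

We denote by $U$ a small ball centred at $q$ such that these estimates, and $-\varphi\asymp\delta$, hold near $\overline U$. The bounded function $-(-\varphi)^\kappa$ is psh on $\Omega$, and its Levi form is bounded below by a positive constant on $\Omega\cap U$.

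\subsection{Attraction and normal families}

The first assertion below is the attraction property of Berteloot \cite{berteloot}, proved with peak and antipeak functions as in \cite{gaussier99}. The first estimate of the second assertion is due to Cho \cite{cho}. Related estimates for discs appear in \cite{edigarian}.

\begin{lem}\label{lem:attraction}
Let $q\in\Sigma$.
\begin{enumerate}
\item Let $h_k:M\to\Omega$ be holomorphic, with $M$ connected. If $h_k(\xi_k)\to q$ for a convergent sequence $\xi_k$ of $M$, then $h_k\to q$ locally uniformly.
\item There is a neighbourhood $U_1$ of $q$ such that every holomorphic $h:\D\to\Omega$ with $Z=h(0)\in U_1$ satisfies, for all $\eta\in(0,1)$,
\[
|h'(0)|\leq C\delta(Z)^{\kappa/2},\qquad|\partial\rho(h'(0))|\leq C_\eta\,\delta(Z)^{1-\eta}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) The negative psh functions $\varphi\circ h_k$ tend to $0$ at $\xi_k$, hence in $L^1_{\rm loc}$ by the maximum principle. Since $V$ is arbitrary in Lemma \ref{lem:barrier}, $h_k\to q$ locally in measure. Let $\chi$ be a cut-off function supported in $U$ and equal to $1$ near $q$. For large $C$, the function $\ell=\chi\log|\cdot-q|-C(-\varphi)^\kappa$ is negative and psh on $\Omega$. The functions $\ell\circ h_k$ tend to $-\infty$ locally in measure, hence locally uniformly by the mean value inequality. This suffices, since $\ell$ is bounded outside each neighbourhood of $q$.

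(2) By (1), we can choose $U_1$ so that $h(\frac12\overline\D)\subset U$. For small $c>0$, the function $-(-\varphi)^\kappa-c|\cdot-Z|^2$ is psh on $\Omega\cap U$. So the mean of $|h-Z|^2$ on $|\zeta|=1/2$ is $O(\delta(Z)^\kappa)$, which gives the first estimate.

Put $s=\delta(Z)^\eta/4$. Since $\varphi\circ h$ is subharmonic, the mean of $|\rho\circ h|$ on $s\D$ is $O(\delta(Z))$. The derivatives of $\rho\circ h$ on $\frac14\D$ are bounded independently of $h$. So on $s\D$ this function differs by $O(\delta(Z))$ from its Taylor polynomial of degree $\lceil1/\eta\rceil$. Norms on polynomials of that degree are all equivalent, whence $s\,|d(\rho\circ h)(0)|\leq C_\eta\delta(Z)$.
\end{proof}

In particular, $f_j\to p$ locally uniformly. This has global consequences.

\begin{lem}\label{lem:taut}
Let $h_k$ be holomorphic maps into $\Omega$, eventually defined on a connected manifold $M$. If $h_k(\xi_k)$ stays in a compact set $K\subset\Omega$ for a convergent sequence $\xi_k$, then a subsequence of $h_k$ converges locally uniformly to a map $M\to\Omega$.
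\end{lem}

\begin{proof}
Let $M'\Subset M$ be a domain containing $\lim\xi_k$, and take $\varphi$ and $U$ at the point $p$. By Lemma \ref{lem:attraction}(1), if we fix $j$ so that $f_j(K)$ is close enough to $p$, then $f_j\circ h_k(M')\subset U$ for large $k$. By Montel's theorem, a subsequence of $f_j\circ h_k$ converges on $M'$ to a map $h$ into $\overline\Omega\cap\overline U$. Extend $\varphi$ by $0$ to $\partial\Omega\cap\overline U$. The psh function $\varphi\circ h\leq0$ is negative at $\lim\xi_k$, hence everywhere. Thus $h(M')\subset\Omega$ and $h_k\to f_j^{-1}\circ h$ on $M'$. A diagonal argument concludes.
\end{proof}

So $\Omega$ is taut. Consequently it contains no entire curve, and $\Aut(\Omega)$ is a Lie group whose Lie algebra $\g$ consists of the holomorphic vector fields with complete real flow \cite{kobayashi}. We will identify $\Omega$ with a model by means of the following standard consequence.

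\begin{cor}\label{cor:scaling}
Let $\Omega'\subset\C^{n+1}$ be a domain. Let $\Phi_k$ be biholomorphisms from open subsets of $\Omega$ onto open subsets of $\C^{n+1}$. Assume that $\Phi_k$ is eventually defined on $\Omega$, that $\Phi_k^{-1}$ is eventually defined on $\Omega'$, and that $\Phi_k$ converges locally uniformly to a map $\Phi:\Omega\to\Omega'$. Then $\Phi$ is a biholomorphism.
\end{cor}

\begin{proof}
Apply Lemma \ref{lem:taut} to $\Phi_k^{-1}$, with $\xi_k=\Phi_k(o)$. The limit is a two-sided inverse of $\Phi$.
\end{proof}

\subsection{The Green function}

Let $G(\cdot,W)$ be the pluricomplex Green function of $\Omega$, the supremum of the negative psh functions that are $\leq\log|\cdot-W|+O(1)$ near $W$ \cite{klimek}. It is psh, it is invariant under biholomorphisms, and it decreases when the domain grows. In general it is not symmetric.

For $W\in\Omega$ near $q\in\Sigma$, let $B_W\subset\Omega$ be the ball of small fixed radius tangent to $\partial\Omega$ at the point nearest to $W$. In affine coordinates where $B_W$ is the unit ball, comparison with the Green function of $B_W$ gives
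\begin{equation}\label{eq:ball}
-G(Z,W)\geq\frac{(1-|Z|^2)(1-|W|^2)}{2\,|1-\langle Z,W\rangle|^2},\qquad Z\in B_W .
\end{equation}

\begin{lem}\label{lem:green}
Let $K\subset\Omega$ be compact and $q\in\Sigma$.
\begin{enumerate}
\item The functions $G(\cdot,Z)$, $Z\in K$, are uniformly bounded outside a compact subset of $\Omega$.
\item Let $V,\varphi,c$ be as in Lemma \ref{lem:barrier}. If $G(\cdot,W)\geq-a$ on $\Omega\cap V$, then $G(\cdot,W)\geq a\varphi/c$ on $\Omega\cap V$.
\item For $Z\in K$ and $W$ near $q$, we have $-G(W,Z)\lesssim\delta(W)\lesssim-G(Z,W)$. Moreover $-G(W,o)\asymp\delta(W)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\varphi$ be a barrier at $p$. For a large fixed $j$, the bounded negative psh function $\varphi\circ f_j$ is smooth and strictly psh near $K$. Cover $K$ by finitely many charts. For suitable cut-off functions $\chi$ and large $C$, the functions $C\varphi\circ f_j+\chi\log|\cdot-Z|$ are competitors for $G(\cdot,Z)$.

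(2) The function equal to $\max(G(\cdot,W),a\varphi/c)$ in $V$ and to $G(\cdot,W)$ elsewhere is a competitor.

(3) The first inequality follows from (1) and (2). By \eqref{eq:ball}, $-G(\cdot,W)\gtrsim\delta(W)$ on a fixed small ball near the centre of $B_W$. This bound spreads to $K$, since $-G(\cdot,W)$ is positive and plurisuperharmonic. The last lower bound is Hopf's lemma for $G(\cdot,o)$ in the balls $B_W$.
\end{proof}

\subsection{Boundary regularity}

Let $\Omega'$ be a second domain of the same dimension satisfying the hypotheses of Theorem \ref{thm:main}, for instance $\Omega$ itself or a model. Primes refer to $\Omega'$. The next lemma is a local form of the H\"older estimate of Diederich and Forn\ae ss \cite{df}.

\begin{lem}\label{lem:holder}
Let $q\in\Sigma$, $q'\in\Sigma'$, and let $V_0$ be a neighbourhood of $q$. There are neighbourhoods $V$ of $q$ and $V'$ of $q'$ with the following property. The biholomorphisms $h:\Omega\to\Omega'$ such that $h^{-1}(o')\notin V_0$ and $h(\Omega\cap V)\cap V'\neq\emptyset$ map $\Omega\cap V$ into the chart at $q'$, and are uniformly H\"older continuous on $\Omega\cap V$.
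\end{lem}

\begin{proof}
Let $K'\subset\Omega'$ be a compact set outside which $G'(\cdot,o')$ is bounded. By Lemma \ref{lem:attraction}(1), the sets $h^{-1}(K')$ avoid a fixed neighbourhood of $q$. There, the functions $G(\cdot,h^{-1}(o'))=G'(h(\cdot),o')$ are uniformly bounded. By Lemma \ref{lem:green}(2), they are $O(\delta)$ near $q$. Hence, if $Z$ is near $q$ and $h(Z)$ lies in a small fixed ball $U'$ centred at $q'$, Lemma \ref{lem:green}(3) gives $\delta'(h(Z))\lesssim\delta(Z)$. Apply Lemma \ref{lem:attraction}(2) to the images of affine discs centred at $Z$, of radius $\asymp\delta(Z)$. We obtain
\begin{equation}\label{eq:derivative}
\|Dh(Z)\|\lesssim\delta'(h(Z))^{\kappa/2}\delta(Z)^{-1}\lesssim\delta(Z)^{\kappa/2-1}.
\end{equation}
Two points $Z,W\in\Omega$ near $q$ are joined by a path along which $\int\delta^{\kappa/2-1}\lesssim|Z-W|^{\kappa/2}$: move inwards by a multiple of $|Z-W|$, then across, then back. Take $V'\Subset U'$ and $V$ small. If such a path joins two points of $V$ and its image starts in $V'$, then by \eqref{eq:derivative} the image is too short to leave $U'$. Integrating \eqref{eq:derivative} now gives the lemma.
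\end{proof}

\begin{thm*}[\cite{bell}, \cite{bc}]
A CR homeomorphism with CR inverse between $C^\infty$ pseudoconvex hypersurfaces of finite type in $\C^{n+1}$ is a $C^\infty$ diffeomorphism.
\end{thm*}

\begin{prop}\label{prop:regularity}\leavevmode
\begin{enumerate}
\item Let $h:\Omega\to\Omega'$ be a biholomorphism. If $Z_k\to q\in\Sigma$ and $h(Z_k)\to q'\in\Sigma'$, then $h$ extends to a smooth diffeomorphism between neighbourhoods of $q$ in $\overline\Omega$ and of $q'$ in $\overline{\Omega'}$.
\item Every $T\in\g$ extends smoothly to $\Omega\cup\Sigma$, and $\Re T\rho=0$ on $\Sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By Lemma \ref{lem:holder}, both $h$ and $h^{-1}$ extend continuously. Their boundary values are mutually inverse CR maps, hence are smooth. The components of $h$ and $h^{-1}$ are harmonic, so they are smooth up to the boundary.

(2) We use the averaging argument of Bochner and Montgomery \cite{bm}. Let $\psi^t$ be the flow of $T$, and fix $q\in\Sigma$ and $k\geq1$. By Lemma \ref{lem:holder}, $\psi^t\to\mathrm{id}$ uniformly near $q$ as $t\to0$. By (1), for small $t$ the maps $\psi^t$ are smooth up to the boundary on a fixed closed ball centred at $q$. Their $C^{k+2}$ norm there is a finite lower semicontinuous function of $t$. By Baire's theorem, it is bounded near some small $t_1$.

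Writing $\psi^t=\psi^{-t_1}\circ\psi^{t_1+t}$, we see that $\psi^t$ is bounded in $C^{k+2}$ near $q$ for small $t$. So it tends to the identity in $C^{k+1}$. For small $\epsilon$, the $C^{k+1}$ map $h=\epsilon^{-1}\int_0^\epsilon\psi^t\,dt$ has invertible differential, and $Dh\cdot T=(\psi^\epsilon-\mathrm{id})/\epsilon$. Thus $T$ is $C^k$ near $q$, for all $q$ and $k$. It is tangent to $\Sigma$ because its flow preserves the boundary.
\end{proof}

\section{Contracting automorphisms}\label{s:contraction}

After extraction, the sequence $f_j^{-1}(o)$ either tends to $p$ or avoids a neighbourhood of $p$. Both cases occur. In the ball, the powers of a parabolic automorphism are of the first kind, while the dilations of a model are of the second. This section deals with the second case.

\begin{prop}\label{prop:hyperbolic}
If $f_j^{-1}(o)$ avoids a neighbourhood of $p$, then the conclusion of Theorem \ref{thm:main} holds.
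\end{prop}

\subsection{An attracting fixed point near $p$}

By Lemma \ref{lem:holder}, $f_j\to p$ uniformly on $\Omega\cap V$ for some neighbourhood $V$ of $p$. By Proposition \ref{prop:regularity}, for large $j$ the maps $f_j$ extend to local diffeomorphisms on $\overline\Omega\cap V$.

\begin{lem}
For large $j$, the map $f=f_j$ has a fixed point $q\in\Sigma\cap V$ such that $f^k(p)\to q$ and $f^k\to q$ locally uniformly on $\Omega$. All eigenvalues of $Df(q)$ have modulus less than $1$.
\end{lem}

\begin{proof}
The functions $G(\cdot,f_j^{-1}(o))=G(f_j(\cdot),o)$ tend to $0$ uniformly on $\Omega\cap V$. By Lemma \ref{lem:green}(2) and (3), there is a small ball $V_1$ centred at $p$ on which $\delta\circ f_j\leq\delta/2$ for large $j$. Let $V_2$ be a much smaller concentric ball, and choose $f=f_j$ with $f(\Omega\cap V_1)\Subset V_2$. Then $\delta\circ f^k\leq2^{-k}\delta$ on $\Omega\cap V_1$. Put $\theta=2^{-\kappa/2}$. Integrating the first inequality of \eqref{eq:derivative}, we get
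\begin{equation}\label{eq:decay}
|f^k(Z)-f^k(W)|\lesssim\theta^k|Z-W|^{\kappa/2},\qquad Z,W\in\overline\Omega\cap V_2 .
\end{equation}
So $f^k$ converges on $\overline\Omega\cap V_2$ to a fixed point $q\in\Sigma$. It converges on $\Omega$ by Lemma \ref{lem:attraction}(1).

Suppose that some eigenvalue has modulus at least $1$. Centre the chart at $q$, and write $Z=Z_s+Z_u$ according to the eigenvalues of modulus $<1$ and $\geq1$. Take $\theta'\in(\theta,1)$ close to $1$. For adapted norms, near $q$, the cone $\{|Z_u|\geq|Z_s|\}$ is preserved by $f$, and $|f(Z)_u|\geq\theta'|Z_u|$ in this cone. The cone is symmetric and has nonempty interior, so it contains points of $\Omega$ arbitrarily close to $q$. By \eqref{eq:decay}, their orbits stay near $q$ and are $O(\theta^k)$. This is a contradiction.
\end{proof}

\subsection{The model at the fixed point}

The next lemma is essentially due to Kim and Yoccoz \cite{ky}, see also \cite{kim}. We include a short proof, in which the Jordan decomposition already supplies the dilation.

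\begin{lem}\label{lem:ky}
There is a biholomorphism from $\Omega$ onto a model $\Omega_P$ which extends to a smooth diffeomorphism near $q$ and sends $q$ to $0$.
\end{lem}

\begin{proof}
The Taylor series of $f$ at $q$ is a formal holomorphic contraction. By the Poincar\'e--Dulac theorem, in suitable formal coordinates $(z,w)$ it is a polynomial automorphism $g$ commuting with the semisimple part $\diag(\mu_1,\dots,\mu_n,\mu)$ of its differential. The form $\partial\rho(q)$ is an eigenvector of the transposed differential, with positive eigenvalue. So we may assume that $0<\mu<1$ and that the formal domain is $\Im w>F(z,\Re w)$, with $dF(0)=0$.

At each finite order, preserving the formal boundary is an algebraic condition. So the boundary is preserved by the hyperbolic component $\Delta=\diag(|\mu_1|,\dots,|\mu_n|,\mu)$ of $g$, that is, $F\circ\Delta=\mu F$. Therefore $F$ is a polynomial independent of $\Re w$. A substitution $w\mapsto w-h(z)$ commuting with $\Delta$ removes its pluriharmonic terms, and leaves a polynomial $P$. Since the type at $q$ is finite, so is the type of $\partial\Omega_P$ at $0$. In particular, the restriction of $P$ to the $k$-th axis is nonzero, of some degree $m_k\geq2$, and $|\mu_k|^{m_k}=\mu$. Put $\rho_P=P-\Im w$. The series $\rho_P\circ g$ is a multiple of $\rho_P$ with the same $\Delta$-weight, so $\rho_P\circ g=\mu\rho_P$.

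Truncating the formal coordinates gives a chart in which $f=g+O(|Z|^\ell)$ and $\rho=\rho_P+O(|Z|^\ell)$, with $\ell$ as large as we wish. On $\Omega_P$, the function $\rho_P$ is a positive multiple of $\lim\mu^{-k}\varphi\circ\Delta^k$, where $\varphi$ is a barrier at $q$. Thus $P$ is psh and $\Omega_P$ is a model.

The map $g$ acts linearly on the finite-dimensional spaces of $\Delta$-homogeneous polynomials. So the $g^{-k}$ have bounded degree and coefficients $O(C^k)$. There is also $\theta_1<1$ such that $|f^k(Z)|+|g^k(Z)|\lesssim\theta_1^k|Z|$ near $q$. Both $C$ and $\theta_1$ are independent of $\ell$, and we choose $\ell$ such that $\theta_1^\ell<\min(\mu,1/C)$. Then the maps $\Phi_k=g^{-k}\circ f^k$ satisfy $|\Phi_{k+1}(Z)-\Phi_k(Z)|\lesssim(C\theta_1^\ell)^k|Z|^\ell$ near $q$. Hence they converge locally uniformly on $\Omega$ to a map $\Phi$, with $\Phi(Z)=Z+O(|Z|^\ell)$ near $q$.

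Since $\rho_P\circ\Phi_k=\mu^{-k}\rho\circ f^k+o(1)$, the psh function $\rho_P\circ\Phi$ is $\leq0$. It is negative at $(0,i\epsilon)$ for small $\epsilon$, hence everywhere. Likewise $\mu^{-k}\rho\circ g^k\to\rho_P$, so $\Phi_k^{-1}$ is eventually defined on $\Omega_P$. Corollary \ref{cor:scaling} and Proposition \ref{prop:regularity}(1) complete the proof.
\end{proof}

\subsection{Moving $p$ to the fixed point: Proof of Proposition \ref{prop:hyperbolic}}

It remains to find an automorphism whose extension sends $p$ to $q$. We view $\g$ as an algebra of real vector fields on $\Sigma$, and let $d(\xi)$ be the dimension of the space of their values at $\xi$. The function $d$ is lower semicontinuous, and invariant under the extensions of automorphisms. Since $f_j(q)\to p$, we have $d(p)\leq d(q)$.

Choose $X_1,\dots,X_e\in\g$, with $e=d(q)$, which are independent at $q$. The points $\exp(t_1X_1)\cdots\exp(t_eX_e)(q)$, for small $t_i$, form an $e$-dimensional submanifold $\mathcal O$ of $\Sigma$ on which $d=e$. Let $X_0\in\g$ generate the dilations provided by Lemma \ref{lem:ky}. It vanishes at $q$ and has invertible linear part. So the equation $X_0(\xi)\in\operatorname{Span}(X_1(\xi),\dots,X_e(\xi))$ defines an $e$-dimensional submanifold near $q$. This submanifold contains $\mathcal O$, hence coincides with it near $q$.

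Thus every $\xi$ near $q$ with $d(\xi)\leq e$ belongs to $\mathcal O$. This applies to $\xi=f^k(p)$ for large $k$, and gives the required automorphism. \qed

\section{Proof of the main theorem}\label{s:main}

From now on, both $f_j(o)$ and $f_j^{-1}(o)$ tend to $p$. In view of Proposition \ref{prop:hyperbolic}, Theorem \ref{thm:main} reduces to Proposition \ref{prop:parabolic}.

\subsection{A vector field with a flow on the half-plane}

Frankel \cite{frankel} obtained one-parameter groups on convex domains by rescaling. Here we do not rescale the domain, and only pass to the limit in the translations along the complex normal.

\begin{prop}\label{prop:field}
There are $T\in\g$ and a positive, locally bounded, plurisuperharmonic function $r$ on $\Omega$ such that:
\begin{enumerate}
\item the complex flow $\psi^\tau(Z)$ of $T$ is defined in $\Omega$ for $\Im\tau>-r(Z)$;
\item $r\circ\psi^{is}\geq s$ for all $s>0$;
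\item near $p$, in each cone $|Z-p|\leq C\delta(Z)$, we have $r(Z)\gtrsim1/\delta(Z)$.
\end{enumerate}
\end{prop}

\begin{proof}
Take a chart $(z,w)$ centred at $p$, with $\rho=F(z,\Re w)-\Im w$ and $dF(0)=0$. For $Z,W$ in a compact set and $j$ large, Lemma \ref{lem:green}(3) gives
\[
\delta(f_j(Z))\gtrsim-G(f_j(Z),W)=-G(Z,f_j^{-1}(W))\gtrsim\delta(f_j^{-1}(W)).
\]
The same holds with $f_j$ and $f_j^{-1}$ exchanged. With $\delta_j=\delta(f_j(o))$, we get the Harnack inequality
\[
\delta\circ f_j\asymp\delta_j\asymp\delta\circ f_j^{-1}\quad\text{on each compact set}.
\]
The functions $r_j=\delta\circ f_j/\delta_j$ therefore differ by $o(1)$, locally uniformly, from the plurisuperharmonic functions $-\varphi\circ f_j/\delta_j$. After extraction, they converge in $L^1_{\rm loc}$ to a positive, locally bounded, plurisuperharmonic function $r$.

Let $T_j$ be the pull-back of $\delta_j\partial_w$ by $f_j$. Its flow is $\psi_j^\tau(Z)=f_j^{-1}\bigl(f_j(Z)+(0,\tau\delta_j)\bigr)$. Since $dF(0)=0$, locally uniformly in $(\tau,Z)$ we have
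\begin{equation}\label{eq:shift}
\delta\bigl(f_j(Z)+(0,\tau\delta_j)\bigr)=\delta_j\bigl(r_j(Z)+\Im\tau+o(1)\bigr).
\end{equation}
By Hartogs' lemma, the maps $(\tau,Z)\mapsto\psi_j^\tau(Z)$ are eventually defined on the connected open set $\{\Im\tau>-r(Z)\}$. By Lemma \ref{lem:taut}, a subsequence converges to a map $\psi$ into $\Omega$. Then $T_j$ converges to a holomorphic vector field $T$, and $\partial_\tau\psi=T\circ\psi$. This proves (1), and in particular $T\in\g$.

The flow map $\psi^{is}$ is a local biholomorphism. So for large $j$, the image under $\psi_j^{is}$ of a small ball around $Z$ covers a fixed neighbourhood of $\psi^{is}(Z)$. By \eqref{eq:shift}, $r_j\geq s-o(1)$ on this neighbourhood, and (2) follows.

Finally, put $W_j=f_j^{-1}(o)$. For each $Z$ and large $j$, we have $\delta(f_j(Z))\gtrsim-G(Z,W_j)$, with a constant independent of $Z$. Moreover $\delta(W_j)\asymp\delta_j$. Passing to the limit in \eqref{eq:ball}, we find $r(Z)\gtrsim(1-|Z|^2)/|1-\langle Z,p\rangle|^2$ in the inner ball tangent at $p$. This gives (3).
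\end{proof}

\subsection{The hidden dilation}

By Proposition \ref{prop:regularity}, $T$ has a Taylor series at $p$, and this series is holomorphic. Given integers $m_k\geq2$, we put
\[
a_k=2/m_k\in(0,1],\qquad H=\sum a_kz_k\partial_{z_k},\qquad\tau^Hz=(\tau^{a_1}z_1,\dots,\tau^{a_n}z_n).
\]
We assign the \textit{weight} $a_k$ to $z_k$ and $\bar z_k$, so that the polynomial of a model has weight $2$. We assign the weight $1$ to $w$ and to $u=\Re w$. These weights will be the rates of decay along the orbits of $T$. The symbol $[>s]$ denotes a smooth function whose Taylor series contains only monomials of weight greater than $s$.

\begin{prop}\label{prop:dilation}
After multiplying $T$ by a positive constant, there are a model $\Omega_P$ and a holomorphic chart $(z,w)$ centred at $p$, in which $\Omega=\{\Im w>F(z,u)\}$ and $T=A\partial_w+\sum B_k\partial_{z_k}$, with
\[
F=P(z)+[>2],\qquad A=w^2+[>2],\qquad B_k=wE_k(z)+b_kw^2+[>1+a_k].
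\]
Here $b_k\in\C$ is zero unless $a_k=1$, and $E_k$ is a homogeneous polynomial of weight $a_k$. The vector field $E=\sum E_k\partial_{z_k}$ is a sum $H+iR+N$ of three commuting fields, where $R$ is real diagonal and $N$ has nilpotent linear part.
\end{prop}

The proof is postponed to Section \ref{s:dilation}. At this stage, the dilation $H$ preserves only the leading part of the boundary. The rest of the present section turns it into a symmetry of $\Omega$. We take $\rho=F-\Im w$.

\subsection{Asymptotics of the orbits}

Regard $b=(b_k)$ as a constant vector field, and put $Y=H-E+b$. This field preserves the finite-dimensional space of holomorphic polynomials of weight at most $1$, which contains the coordinates. Its eigenvalues there are imaginary, since $H-E=-iR-N$ and $b$ lowers the weight. Hence the maps $\exp(\sigma Y)$, $\sigma\in\C$, are polynomial automorphisms of bounded degree, and their coefficients grow at most polynomially in $\sigma$ for $|\Im\sigma|\leq\pi$.

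For $\tau\neq0$ with $\arg\tau\in[0,\pi]$, define
\[
y_\tau(z,w)=\exp\bigl(-(\log\tau)Y\bigr)(\tau^Hz).
\]

\begin{lem}\label{lem:orbits}
As $\tau\to\infty$ in the closed upper half-plane, locally uniformly on $\Omega$, we have $\psi^\tau\to p$ and $\tau\,w\circ\psi^\tau\to-1$, and $y_\tau\circ\psi^\tau$ converges to a holomorphic map $y:\Omega\to\C^n$.
\end{lem}

\begin{proof}
\textit{A trapping region.} Choose $\eta>0$ such that all weights are integer multiples of $3\eta$. For a small $\eta'>0$, let $\mathcal U_\tau$ be the set of points of $\Omega$, in the chart, where
\[
|\tau+1/w|<|\tau|^{1-\eta},\qquad|y_\tau|<|\tau|^{\eta'}.
\]
These sets shrink to $p$ as $\tau\to\infty$. Consider a trajectory $Z(\tau)=(z,w)$ of $T$, at a large time $\tau$ such that $Z(\tau)\in\overline{\mathcal U_\tau}$, and put $x=\tau^Hz$. Then $w=-\tau^{-1}(1+O(|\tau|^{-\eta}))$. Proposition \ref{prop:dilation} and Taylor's formula give, for some integer $d$,
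\[
1-\frac A{w^2}=O\bigl(|\tau|^{-3\eta}(1+|x|)^d\bigr),\qquad
\frac{dx}{d\tau}=\frac{Y(x)}\tau+O\bigl(|\tau|^{-1-\eta}(1+|x|)^d\bigr).
\]
Both $x$ and the differential of $\exp(-(\log\tau)Y)$ at $x$ are bounded by a polynomial in $|y_\tau|$ and $\log|\tau|$. So, if $\eta'$ is small enough,
\begin{equation}\label{eq:ode}
\frac d{d\tau}\Bigl(\tau+\frac1w\Bigr)=O(|\tau|^{-2\eta}),\qquad\frac d{d\tau}\,y_\tau(Z(\tau))=O(|\tau|^{-1-\eta/2}).
\end{equation}
For $\tau=is$, these derivatives are negligible compared with those of $s^{1-\eta}$ and $s^{\eta'}$. Hence there is $s_0$ such that, if $Z(is)\in\mathcal U_{is}$ for one $s\geq s_0$, the same is true for all larger $s$. Along the imaginary axis, \eqref{eq:ode} then shows that $\tau+1/w=O(|\tau|^{1-2\eta})$ and that $y_\tau(Z(\tau))$ converges.

Let $\mathcal B$ be the open set of all $Z\in\Omega$ such that $\psi^{is}(Z)\in\mathcal U_{is}$ for some $s\geq s_0$. For $Z\in\mathcal B$, integrate \eqref{eq:ode} along a large half-circle $|\tau|=s$, starting from $is$. The two quantities vary by $O(s^{1-2\eta})$ and $O(s^{-\eta/2})$. So $\psi^\tau(Z)$ stays in $\mathcal U_\tau$, and the conclusions of the lemma hold locally uniformly on $\mathcal B$.

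\smallskip
\textit{The set $\mathcal B$ is not empty.} For large $s_1$, the point $Z_1=(0,i/s_1)$ belongs to $\mathcal U_{is_1}$. Apply the above to the trajectory $\psi^{\tau-is_1}(Z_1)$. At the point $\psi^{is}(Z_1)$ we get $is+1/w=O(s^{1-2\eta})$ and $|z_k|\leq s^{-a_k+o(1)}$. Thus $Z_1\in\mathcal B$. By Lemma \ref{lem:attraction}(1), it follows that $\psi^{is}\to p$ locally uniformly on $\Omega$.

\smallskip
\textit{The set $\mathcal B$ is all of $\Omega$.} For integers $s\to\infty$, the functions
\[
v_s=\frac1{\log s}\log\max\bigl(s^{2\eta}|1+isw|,\ s^{a_1}|z_1|,\dots,s^{a_n}|z_n|\bigr)\circ\psi^{is}
\]
are eventually defined on $\Omega$, psh, and locally uniformly bounded above. The upper semicontinuous regularization $v$ of $\limsup v_s$ is psh or identically $-\infty$, and $v\leq0$ on $\mathcal B$. If $\mathcal B\neq\Omega$, some coordinate ball contained in $\mathcal B$ has a boundary point $Z\in\Omega\setminus\mathcal B$. A ball is not thin at its boundary points, so $v(Z)\leq0$. At the point $\psi^{is}(Z)$, this gives $|is+1/w|\leq s^{1-2\eta+o(1)}$ and $|y_{is}|\leq s^{o(1)}$. Hence $Z\in\mathcal B$, which is a contradiction.
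\end{proof}

\subsection{Scaling along the real flow}

We now let $t\to+\infty$ or $t\to-\infty$, and $\pm$ denotes the sign of $t$. Put
\[
Y_\pm=H-E\pm b,\qquad\Gamma_t=|t|^{-H}\circ\exp\bigl((\log|t|)Y_\pm\bigr),\qquad\Theta=e^{-i\pi H}\circ\exp(i\pi Y).
\]
The map $e^{-i\pi H}$ sends $Y$ to $Y_-$, and $\log t=\log|t|+i\pi$ for $t<0$. So Lemma \ref{lem:orbits} says that $\Gamma_t^{-1}\circ z\circ\psi^t$ converges to $y_+:=y$ as $t\to+\infty$, and to $y_-:=\Theta\circ y$ as $t\to-\infty$.

\begin{lem}\label{lem:twomaps}
There are biholomorphisms $\Phi_\pm=(y_\pm,\lambda_\pm):\Omega\to\Omega_P$ that send $T$ to $\partial_w$.
\end{lem}

\begin{proof}
We first check that the real flow of $Y_\pm$ preserves $P$ up to pluriharmonic terms. Since $T$ is tangent to the boundary, we have
\begin{equation}\label{eq:tangent}
\Im A=2\Re\Bigl(\sum B_kF_{z_k}\Bigr)+F_u\Re A\qquad\text{for }w=u+iF(z,u).
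\end{equation}
We will see in Section \ref{ss:jordan}, as a by-product of the proof of Proposition \ref{prop:dilation}, that this implies
\begin{equation}\label{eq:EP}
\Re EP=P=\Re HP.
\end{equation}
Next, the polynomial $P(z+sb)=P(z)+2s\Re bP(z)+s^2\cdot\mathrm{const}$ is psh for all real $s$. So $\Re bP$ is pluriharmonic. Integrating along the flow of $Y_\pm$, we get
\[
P\circ\exp\bigl((\log|t|)Y_\pm\bigr)=P+\Im h_t,
\]
where $h_t$ is a holomorphic polynomial of bounded degree, whose coefficients grow polynomially in $\log|t|$.

For a real number $u_t$, define an automorphism of $\C^{n+1}$ by
\[
\Lambda_t(\xi,\lambda)=\bigl(\Gamma_t(\xi),\ u_t+t^{-2}(\lambda+h_t(\xi))\bigr),
\]
and set $\Phi_t=\Lambda_t^{-1}\circ\psi^t=(\xi_t,\lambda_t)$. We know that $\xi_t\to y_\pm$. We choose $u_t$ so that $\Re\lambda_t(o)=0$. By Lemma \ref{lem:orbits}, $u_t=O(1/|t|)$. Since $F=P+[>2]$, we have
\begin{equation}\label{eq:limit}
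t^2\rho\circ\Lambda_t(\xi,\lambda)=P(\xi)-\Im\lambda+o(1),
\end{equation}
uniformly as long as $\xi$ is bounded and the last coordinate of $\Lambda_t(\xi,\lambda)$ is $O(1/|t|)$. Thus $\Phi_t^{-1}$ is eventually defined on $\Omega_P$, and $\Im\lambda_t\geq P\circ\xi_t-o(1)$ locally uniformly on $\Omega$.

We claim that $\Im\lambda_t(o)$ is bounded. Otherwise it tends to $+\infty$ along a subsequence. Then, by \eqref{eq:limit}, the maps $\xi\mapsto\Phi_t^{-1}(\xi,\lambda_t(o))$ are eventually defined on $\C^n$. They send $\xi_t(o)$ to $o$. By Lemma \ref{lem:taut} they subconverge to a map $\C^n\to\Omega$, which must be constant. This is absurd, because their compositions with the convergent maps $\xi_t$ are the identity.

So the imaginary parts of the holomorphic functions $\lambda_t$ are locally uniformly bounded below, and $\lambda_t(o)$ is bounded. A subsequence of $\Phi_t$ therefore converges to a map $\Phi_\pm=(y_\pm,\lambda_\pm)$ with $\Im\lambda_\pm\geq P\circ y_\pm$.

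By Lemma \ref{lem:orbits}, $|B_k\circ\psi^t|\leq|t|^{-1-a_k+o(1)}$ and $t^2A\circ\psi^t\to1$. Hence $|T\xi_t|\leq|t|^{-1+o(1)}$, and $T\lambda_t=t^2A\circ\psi^t-dh_t(T\xi_t)\to1$. This means that $\Phi_\pm\circ\psi^\tau=\Phi_\pm+(0,\tau)$. Taking $\tau=-is$ with $s>0$ small, we see that the inequality $\Im\lambda_\pm\geq P\circ y_\pm$ is strict. Corollary \ref{cor:scaling} concludes.
\end{proof}

\subsection{Comparing the two ends: Proof of Proposition \ref{prop:parabolic}}

The automorphism $\Phi_-\circ\Phi_+^{-1}$ of $\Omega_P$ preserves $\partial_w$. So it has the form $(z,w)\mapsto(\Theta(z),w+h(z))$ with $h$ entire, and $P\circ\Theta-P=\Im h$ is pluriharmonic. By homogeneity, the same holds with $\Theta$ replaced by $e^{-sH}\circ\Theta\circ e^{sH}$. As $s\to+\infty$, these maps converge to
\[
\Theta_0=\exp(-i\pi E)=e^{-i\pi H}\,e^{\pi R}\,\exp(-i\pi N).
\]
So $P\circ\Theta_0-P$ is pluriharmonic. It has no holomorphic or antiholomorphic monomial, because $\Theta_0(0)=0$. Hence $P\circ\Theta_0=P$.

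On the space of real homogeneous polynomials of weight $2$, the three commuting factors above are respectively elliptic, hyperbolic and unipotent. So each of them fixes $P$. Now $e^{-i\pi H}$ multiplies $z^\alpha\bar z^\beta$ by $\exp\bigl(-2\pi i\sum(\alpha_k-\beta_k)/m_k\bigr)$. For a monomial of $P$, the numbers $\sum\alpha_k/m_k$ and $\sum\beta_k/m_k$ are positive, have sum $1$, and differ by an integer. So both are equal to $1/2$.

It follows that $P(w^{-H}z)=|w|^{-2}P(z)$ for $w\neq0$. Let $m$ be a common multiple of the $m_k$. The function $P(\zeta^{m/m_1}z_1,\dots,\zeta^{m/m_n}z_n)=|\zeta|^mP(z)$ is subharmonic in $\zeta$, so $P\geq0$. Therefore $\iota(z,w)=(w^{-H}z,-1/w)$ is an automorphism of $\Omega_P$. As $s\to+\infty$, we have $\psi^{is}(o)\to p$ and
\[
\iota\circ\Phi_+(\psi^{is}(o))=\iota\bigl(\Phi_+(o)+(0,is)\bigr)\to0 .
\]
By Proposition \ref{prop:regularity}(1), the biholomorphism $\iota\circ\Phi_+$ extends to a smooth diffeomorphism near $p$, sending $p$ to $0$. \qed

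\section{Existence of the hidden dilation: Proof of Proposition \ref{prop:dilation}}\label{s:dilation}

We prove here Proposition \ref{prop:dilation} and the identity \eqref{eq:EP}. From Section \ref{s:main}, we use only Proposition \ref{prop:field} and the tangency relation \eqref{eq:tangent}, which holds in any chart where the boundary is a graph. Bedford and Pinchuk \cite{bp94} analysed tangent vector fields according to weights given in advance by convexity. Here the weights have to be extracted from $T$.

\subsection{Orders along formal curves}

We use formal normal coordinates $(z,w)$ at $p$ (\cite{ber}, Ch.~IV). In these,
\[
\rho=F(z,u)-\Im w,\qquad F=F_0(z)+uF_1(z)+u^2F_2(z)+\cdots,
\]
and every monomial of every $F_k$ involves both $z$ and $\bar z$. They are obtained by removing the monomials $z^\alpha u^k$ degree by degree, with substitutions $w\mapsto w+cz^\alpha w^k$. The normal form is preserved by formal changes of $z$ alone. Each statement below concerns a finite jet. When an estimate is needed, we truncate the coordinates and the curves at a high enough order.

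A \textit{curve} is a nonzero $\gamma\in(\zeta\,\C[[\zeta]])^n$. For a formal series $h(z,\bar z)$, let $\nu_\gamma(h)$ be the order of $h\circ\gamma$ in $(\zeta,\bar\zeta)$. Since the type at $p$ is finite, there is $C$ such that
\begin{equation}\label{eq:type}
2\leq\nu_\gamma(F_0)\leq C\operatorname{ord}\gamma\qquad\text{for all curves }\gamma.
\end{equation}

\begin{lem}\label{lem:curves}
Let $\gamma$ be a curve and $m=\nu_\gamma(F_0)$. Give $\zeta,\bar\zeta$ the degree $1/m$, and $w,\bar w$ the degree $1$. Then the components of $T(\gamma(\zeta),w)$ contain only monomials of degree $>1$, and $(T\rho)(\gamma(\zeta),w)$ contains only monomials of degree $\geq2$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:attraction}(2) to the disc $\tau\mapsto\psi^{r(Z)\tau}(Z)$. Near $p$, for every $\eta>0$, we get
\begin{equation}\label{eq:Tbounds}
|T|\lesssim\delta^{\kappa/2}/r,\qquad|T\rho|\leq C_\eta\,\delta^{1-\eta}/r.
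\end{equation}
Fix a small $c_0>0$, and let $\epsilon\to0$. For $|\zeta|\leq2c_0\epsilon^{1/m}$ and $|w-i\epsilon|\leq\epsilon/2$, we have $|F(\gamma(\zeta),u)|\leq\epsilon/4$. So the point $(\gamma(\zeta),w)$ lies in $\Omega$, and $\delta\asymp\epsilon$ there.

For $|\zeta|\leq\epsilon$, this point lies in a fixed cone at $p$, so $r\gtrsim1/\epsilon$ by Proposition \ref{prop:field}(3). The function $r(\gamma(\zeta),w)$ is positive and superharmonic in $\zeta$. Compare it with a multiple of $\log(2c_0\epsilon^{1/m}/|\zeta|)$ on the annulus $\epsilon\leq|\zeta|\leq2c_0\epsilon^{1/m}$. This gives $r\gtrsim1/(\epsilon|\log\epsilon|)$ for $|\zeta|\leq c_0\epsilon^{1/m}$.

On these smaller bidiscs, \eqref{eq:Tbounds} yields $|T|\lesssim\epsilon^{1+\kappa/2}|\log\epsilon|$ and $|T\rho|\lesssim\epsilon^{2-\eta}|\log\epsilon|$. On the other hand, if the lowest homogeneous part of a smooth function has degree $s$, its supremum on the bidisc is $\asymp\epsilon^s$. The lemma follows.
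\end{proof}

Write $T=A\partial_w+\sum B_k\partial_{z_k}$, and expand
\[
B=B^0(z)+wE(z)+w^2B^2(z,w).
\]
By the lemma, $A(0,w)$ and $B(0,w)$ are $O(w^2)$, so that $E(0)=0$. Moreover
\begin{equation}\label{eq:B0}
\nu_\gamma(B^0_k)>\nu_\gamma(F_0)\qquad\text{for all }\gamma\text{ and }k.
\end{equation}
Consider \eqref{eq:tangent} as an identity of formal series in $(z,\bar z,u)$, and set $\bar z=0$. Then $F$, $F_u$ and the $F_{z_k}$ vanish, and there remains
\[
A(z,u)-\bar A(0,u)=2i\sum\bar B_k(0,u)\,F_{\bar z_k}|_{\bar z=0}.
\]
The right-hand side is divisible by $u^2$ and vanishes for $z=0$. Consequently,
\begin{equation}\label{eq:A}
A=w^2\bigl(c+O(z,w)\bigr)\quad\text{with }c\in\R .
\end{equation}

\subsection{Positivity of the quadratic term}

\begin{lem}
We have $c>0$.
\end{lem}

\begin{proof}
The forward flow of $iT$ preserves $\Omega$, so $\Re(iT\rho)\leq0$ on the boundary. Along the boundary curve $z=0$, we have $2\Re(iT\rho)=-cu^2+O(u^3)$. Thus $c\geq0$.

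Suppose that $c=0$. By \eqref{eq:B0} applied to lines, $B^0=O(|z|^3)$. So, as $\epsilon\to0$, the fields $\epsilon^{-2}T(\epsilon Z)$ converge locally uniformly on $\{\Im w>0\}$ to a field which has no $\partial_w$ component and is affine in $z$. The complex flow of this limit is complete and preserves $w$.

Fix $L>0$. For small $\epsilon$, the flow of $-iT$ starting at a point $(0,w)$ with $|w-i\epsilon|\leq\epsilon/2$ therefore stays in $\Omega$ during the time $L/\epsilon$. By Proposition \ref{prop:field}(2), $r(0,w)\geq L/\epsilon$ on this small disc. Now $r(0,\cdot)$ is positive and superharmonic on a fixed disc $|w-i\epsilon_0|<\epsilon_0$. In it, the small disc has harmonic measure $\gtrsim\epsilon$ as seen from the centre. Hence $r(0,i\epsilon_0)\gtrsim L$, with a constant independent of $L$. This contradicts the finiteness of $r$.
\end{proof}

We replace $T$ by $T/c$, so that $c=1$. The next lemma says that the formal vector field $E$ rescales $F_0$, up to terms which are negligible along every curve.

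\begin{lem}\label{lem:flow}
For every curve $\gamma$ and every $t\in\R$,
\begin{equation}\label{eq:key}
\nu_\gamma\bigl(F_0\circ\exp(tE)-e^{2t}F_0\bigr)>\nu_\gamma(F_0).
\end{equation}
\end{lem}

\begin{proof}
Differentiate \eqref{eq:tangent} with respect to $u$ at $u=0$, where $w=iF_0$ and $\partial w/\partial u=1+iF_1$. We compute modulo the ideal generated by the $z_kF_0$, the $B_k^0$ and their conjugates. By \eqref{eq:A}, the left-hand side gives $2F_0$, and the term $F_u\Re A$ gives $0$. The remaining term gives $2\Re\bigl((1+iF_1)EF_0\bigr)$. By \eqref{eq:B0}, every element of the ideal has order greater than $\nu_\gamma(F_0)$ along $\gamma$.

Next, $T\rho=\sum B_kF_{z_k}+A(F_u+i)/2$. The derivative of this series with respect to $\Im w$, at $w=0$, is $iEF_0$. So Lemma \ref{lem:curves} gives $\nu_\gamma(EF_0)\geq\nu_\gamma(F_0)$. Since $F_1(0)=0$, the product $F_1\,EF_0$ is negligible as well, and
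\begin{equation}\label{eq:infinitesimal}
\nu_\gamma(2\Re EF_0-2F_0)>\nu_\gamma(F_0)\qquad\text{for all }\gamma .
\end{equation}

Put $\gamma_t=\exp(tE)\circ\gamma$. Let $m$ be the minimum of $\nu_{\gamma_t}(F_0)$ over $t\in\R$, and let $Q_t$ be the homogeneous part of order $m$ of $F_0\circ\gamma_t$. Applying \eqref{eq:infinitesimal} to $\gamma_t$, we get $dQ_t/dt=2Q_t$. So $Q_t=e^{2t}Q_0$, and in particular $Q_0\neq0$. This is \eqref{eq:key}.
\end{proof}

\subsection{Passing to the hyperbolic component}\label{ss:jordan}

We come to the step modelled on \cite{pecastaing}, Section 5. After a formal change of $z$, the field $E$ is in Poincar\'e--Dulac normal form:
\[
E=H+iR+N,\qquad H=\sum a_kz_k\partial_{z_k}.
\]
Here $H$ and $R$ are real diagonal, $N$ has nilpotent linear part, and the three fields commute. For the moment the $a_k$ are arbitrary real numbers. Decompose $F_0=\sum_sF_0^{(s)}$ according to the weights that they define, and set $P=F_0^{(2)}$.

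\begin{lem}\label{lem:weights}
For every curve $\gamma$, we have $\nu_\gamma(P)=\nu_\gamma(F_0)$, and $\nu_\gamma(F_0^{(s)})>\nu_\gamma(F_0)$ for $s\neq2$.
\end{lem}

\begin{proof}
Let $m=\nu_\gamma(F_0)$, and let $J$ be the space of $m$-jets of real functions at $0\in\C^n$. The pairs $(g,\lambda)\in\mathrm{GL}(J)\times\R^*$ such that $\nu_\gamma(gF_0-\lambda F_0)>m$ form a Zariski closed set. By Lemma \ref{lem:flow}, this set contains the one-parameter group $(\exp(tE)^*,e^{2t})$. So it contains the Zariski closure of this group, and in particular its hyperbolic component $((e^{tH})^*,e^{2t})$. Thus, for all $t$, the series
\[
F_0\circ e^{tH}-e^{2t}F_0=\sum_{s\neq2}(e^{st}-e^{2t})F_0^{(s)}
\]
has order greater than $m$ along $\gamma$. Only finitely many terms are nonzero in $J$, and the functions $e^{st}-e^{2t}$ are linearly independent. This proves the second assertion, which implies the first.
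\end{proof}

Apply the lemma to the $k$-th coordinate axis, along which $F_0$ has a finite order $m_k\geq2$. We find that $P$ contains a monomial of order $m_k$ in $(z_k,\bar z_k)$. Hence $a_k=2/m_k$, and $H$ is a dilation. In particular $P$ is a polynomial. Since $E$ commutes with $H$, each $E_k$ is a homogeneous polynomial of weight $a_k$.

Next, let $m$ be a common multiple of the $m_k$, and consider the curves $\gamma(\zeta)=(x_k\zeta^{m/m_k})_k$, with $x\neq0$. A homogeneous polynomial of weight $s$ restricts on them to a form of order $sm/2$. By the lemma, $\nu_\gamma(F_0)=m$ for all $x\neq0$. Using the lemma again, and \eqref{eq:B0}, we obtain
\begin{equation}\label{eq:leading}
F_0=P+[>2],\qquad B_k^0=[>2].
\end{equation}
On the same curves, \eqref{eq:infinitesimal} gives $\Re EP=P$. Together with Euler's identity, this proves \eqref{eq:EP}.

\subsection{End of the proof}

It remains to control the dependence of $F$ on $u$, which has weight $1$. Let $d\leq2$ be the least weight of a monomial of $F$, and let $F^{[d]}$ be the part of weight $d$. Monomials divisible by $u^2$ have weight greater than $2$, and those divisible by $u$ have weight greater than $1$. So $d>1$, and
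\[
F^{[d]}=uP_1(z)\ \text{ if }d<2,\qquad F^{[d]}=P(z)+uP_1(z)\ \text{ if }d=2,
\]
where $P_1$ is the part of $F_1$ of weight $d-1$.

Let $\varphi$ be a barrier at $p$. As $t\to+\infty$, the psh functions $t^d\varphi(t^{-H}x,\pm t^{-1}+t^{-d}\lambda)$ converge to a positive multiple of $F^{[d]}(x,\pm1)-\Im\lambda$, locally uniformly where this expression is negative. So $F^{[d]}(\cdot,1)$ and $F^{[d]}(\cdot,-1)$ are psh. The weight of $P_1$ is smaller than that of $P$, so dilating $x$ towards $0$ shows that $P_1$ and $-P_1$ are both psh. Thus $P_1$ is pluriharmonic, and it is zero because the coordinates are normal. We conclude that $d=2$, that $F=P+[>2]$, and that $P$ is psh.

For any curve $\gamma$, the series $P\circ\gamma$ has no harmonic term. So along a holomorphic germ $(\gamma(\zeta),w(\zeta))$, the order of $P-\Im w$ is $\min(\nu_\gamma(P),\operatorname{ord}w)$. By Lemma \ref{lem:weights} and \eqref{eq:type}, $\Omega_P$ has finite type at $0$. Hence it is a model.

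Finally, $A=w^2+[>2]$ by \eqref{eq:A}. In $B_k=B_k^0+wE_k+w^2B_k^2$, the first term is $[>1+a_k]$ by \eqref{eq:leading}, because $a_k\leq1$. So is the last term, except for the monomial $w^2B_k^2(0)$ when $a_k=1$, which we call $b_kw^2$. All the weights are positive, so these expansions survive when we truncate the formal coordinates at a high order. This proves Proposition \ref{prop:dilation}, and completes the proof of Theorem \ref{thm:main}. \qed

\begin{thebibliography}{GKK02}

\bibitem[BER99]{ber} M. S. Baouendi, P. Ebenfelt and L. P. Rothschild, \textit{Real submanifolds in complex space and their mappings}, Princeton Univ. Press, 1999.

\bibitem[BP88]{bp88} E. Bedford and S. Pinchuk, \textit{Domains in $\C^2$ with noncompact groups of holomorphic automorphisms}, Mat. Sb. \textbf{135} (1988).

\bibitem[BP91]{bp91} E. Bedford and S. Pinchuk, \textit{Domains in $\C^{n+1}$ with noncompact automorphism group}, J. Geom. Anal. \textbf{1} (1991).

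\bibitem[BP94]{bp94} E. Bedford and S. Pinchuk, \textit{Convex domains with noncompact groups of automorphisms}, Mat. Sb. \textbf{185} (1994); see also arXiv:math/9203201.

\bibitem[Bel88]{bell} S. Bell, \textit{Local regularity of CR homeomorphisms}, Duke Math. J. \textbf{57} (1988).

\bibitem[BC88]{bc} S. Bell and D. Catlin, \textit{Regularity of CR mappings}, Math. Z. \textbf{199} (1988).

\bibitem[Ber94]{berteloot} F. Berteloot, \textit{Characterization of models in $\C^2$ by their automorphism groups}, Internat. J. Math. \textbf{5} (1994).

\bibitem[BM45]{bm} S. Bochner and D. Montgomery, \textit{Groups of differentiable and real or complex analytic transformations}, Ann. of Math. \textbf{46} (1945).

\bibitem[Cat87]{catlin} D. Catlin, \textit{Subelliptic estimates for the $\bar\partial$-Neumann problem on pseudoconvex domains}, Ann. of Math. \textbf{126} (1987).

\bibitem[Cho92]{cho} S. Cho, \textit{A lower bound on the Kobayashi metric near a point of finite type in $\C^n$}, J. Geom. Anal. \textbf{2} (1992).

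\bibitem[DA82]{dangelo} J. P. D'Angelo, \textit{Real hypersurfaces, orders of contact, and applications}, Ann. of Math. \textbf{115} (1982).

\bibitem[DF79]{df} K. Diederich and J. E. Forn\ae ss, \textit{Proper holomorphic maps onto pseudoconvex domains with real-analytic boundary}, Ann. of Math. \textbf{110} (1979).

\bibitem[DN09]{dn} Do Duc Thai and Ninh Van Thu, \textit{Characterization of domains in $\C^n$ by their noncompact automorphism groups}, Nagoya Math. J. \textbf{196} (2009).

\bibitem[Edi26]{edigarian} A. Edigarian, \textit{Kobayashi completeness of pseudoconvex domains: finite type and a smooth counterexample}, arXiv:2610.28833.

\bibitem[Fra89]{frankel} S. Frankel, \textit{Complex geometry of convex domains that cover varieties}, Acta Math. \textbf{163} (1989).

\bibitem[Gau97]{gaussier97} H. Gaussier, \textit{Characterization of convex domains with noncompact automorphism group}, Michigan Math. J. \textbf{44} (1997).

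\bibitem[Gau99]{gaussier99} H. Gaussier, \textit{Tautness and complete hyperbolicity of domains in $\C^n$}, Proc. Amer. Math. Soc. \textbf{127} (1999).

\bibitem[GKK02]{gkk} H. Gaussier, K.-T. Kim and S. G. Krantz, \textit{A note on the Wong--Rosay theorem in complex manifolds}, Complex Var. Theory Appl. \textbf{47} (2002).

\bibitem[H\"or94]{hormander} L. H\"ormander, \textit{Notions of convexity}, Birkh\"auser, 1994.

\bibitem[IK99]{ik} A. V. Isaev and S. G. Krantz, \textit{Domains with non-compact automorphism group: a survey}, Adv. Math. \textbf{146} (1999).

\bibitem[KY11]{ky} K.-T. Kim and J.-C. Yoccoz, \textit{CR manifolds admitting a CR contraction}, J. Geom. Anal. \textbf{21} (2011).

\bibitem[Kim12]{kim} S.-Y. Kim, \textit{Domains with hyperbolic orbit accumulation boundary points}, J. Geom. Anal. \textbf{22} (2012).

\bibitem[Kli91]{klimek} M. Klimek, \textit{Pluripotential theory}, Oxford Univ. Press, 1991.

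\bibitem[Kob98]{kobayashi} S. Kobayashi, \textit{Hyperbolic complex spaces}, Springer, 1998.

\bibitem[Mor05]{morris} D. W. Morris, \textit{Ratner's theorems on unipotent flows}, Univ. of Chicago Press, 2005.

\bibitem[NN20]{nn} Ninh Van Thu and Nguyen Quang Dieu, \textit{Some properties of $h$-extendible domains in $\C^{n+1}$}, J. Math. Anal. Appl. \textbf{485} (2020).

\bibitem[Pec17]{pecastaing} V. Pecastaing, \textit{Essential conformal actions of $\mathrm{PSL}(2,\R)$ on real-analytic compact Lorentz manifolds}, Geom. Dedicata \textbf{188} (2017).

\bibitem[Ros79]{rosay} J.-P. Rosay, \textit{Sur une caract\'erisation de la boule parmi les domaines de $\C^n$ par son groupe d'automorphismes}, Ann. Inst. Fourier \textbf{29} (1979).

\bibitem[Ver09]{verma} K. Verma, \textit{A characterization of domains in $\C^2$ with noncompact automorphism group}, Math. Ann. \textbf{344} (2009).

\bibitem[Won77]{wong} B. Wong, \textit{Characterization of the unit ball in $\C^n$ by its automorphism group}, Invent. Math. \textbf{41} (1977).

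\bibitem[Yu94]{yu} J. Yu, \textit{Peak functions on weakly pseudoconvex domains}, Indiana Univ. Math. J. \textbf{43} (1994).

\bibitem[Zim20]{zimmer} A. Zimmer, \textit{The automorphism group and limit set of a bounded domain I: the finite type case}, Adv. Math. \textbf{366} (2020).

\end{thebibliography}

\end{document}
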